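# The Limit Laws of Self-Normalized Sums for Every Exponent and Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper determines when a sum of iid random vectors, divided by the $\ell_p$ norm of their lengths, has a nonconstant limit law. For every $0<p\le\infty$ and every dimension, this happens only if the summands are attracted to a strictly stable law or have a slowly varying tail. Hence the limits of the kind found by Logan, Mallows, Rice and Shepp in 1973 are the only nontrivial ones. This was previously known for real summands with $p=2$, and for some cases with nonnegative summands.

The proof treats the summands as users of a wireless network and gives each an artificial fading coefficient. The random norm is thereby replaced by the path loss of the strongest user, and conditioning on that user forces a power law. A counterexample shows that, at $p=1$, the Euclidean length cannot be replaced by an arbitrary norm.

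## I. Introduction

A sum divided by a norm of its own terms requires no knowledge of the scale of the data. The $\ell_2$ norm gives Student's statistic, and the $\ell_\infty$ norm measures how far one observation dominates the sample. Such ratios converge in distribution when the summands are suitably attracted to a stable law. The converse is harder, because the random denominator hides the scale at which the tail would have to be examined.

This paper proves the converse for all exponents and dimensions.

### A. Self-Normalization and Related Work

Darling [1] found the limit of the sum divided by the largest term, and Logan, Mallows, Rice and Shepp [2] treated general $\ell_p$ norms. The latter authors conjectured that stable laws produce the only nontrivial limits. For real summands and $p=2$, Giné, Götze and Mason [3] proved the Gaussian part of the conjecture, and Chistyakov and Götze [4] proved the rest.

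For nonnegative summands, converses are known for the ratio of sum to maximum [5], [6] and for the expected ratio of the sum of squares to the squared sum [7]. Breiman's conjecture concerns averages of marks that are independent of their weights. It was proved under a moment condition in [8], and a proof for integrable marks is given in [9]. In our problem, the sign or direction of a summand may depend arbitrarily on its size. Other work characterizes Gaussian limits under matrix normalization [10], [11] and for triangular arrays [12]. To our knowledge, the general converse was open for signed summands with $p\ne2$, and for vectors.

Our method comes from the analysis of successive interference cancellation by Zhang and Haenggi [13]. They order the users of a power-law Poisson network by received power, induce artificial exponential fading, and separate the strongest users from the rest. This gives closed forms such as their Theorem 1 and Lemma 6. We run that calculation backward, starting from an arbitrary law and deducing the power law.

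Some ingredients have other sources. The joint transform of the sum and the norm is used in [2], [4]. Conditioning on an extreme term and Tauberian inversion appear in [1], [5]. Moment bounds were derived from tightness in [3], and tilts like ours appear in self-normalized large deviations [14].

### B. Contributions and Organization

The contributions are as follows.

- We show that a nonconstant limit forces strictly stable attraction or a slowly varying tail, for all $0<p\le\infty$ and $d\ge1$ (Section II). This includes Darling's ratio with signed summands. The case $d=1$, $p=2$ is the theorem of [4], which we do not use.
- We show that convergence makes an exponential tilt of the summands asymptotically equivalent to a change of scale (Section IV).
- We deduce regular variation and identify the limit (Sections V and VI).
- We show that the result fails at $p=1$ if lengths in $\mathbb R^2$ are measured in the $\ell_1$ norm (Section VII).

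Section II states the main result, and Section III introduces the induced fading. Sections IV–VI give the proof, with the longer steps deferred to the appendices. Section VII examines the choice of norm, and Section VIII concludes.

## II. Model and Main Result

### A. The Self-Normalized Sum

**Definition 1.** Let $X,X_1,X_2,\dots$ be iid in $\mathbb R^d$, let $|\cdot|$ be the Euclidean norm, and fix $0<p\le\infty$. Put
$$S_n=\sum_{i\le n}X_i,\qquad V_n=\Big(\sum_{i\le n}|X_i|^p\Big)^{1/p},\qquad T_n=S_n/V_n,$$
where $V_n=\max_{i\le n}|X_i|$ if $p=\infty$, and $0/0=0$.

**Definition 2.** The vector $X$ is of *type* $\alpha\in(0,2]$ if $S_n/a_n\Rightarrow S$ for some constants $a_n>0$ and a nonconstant strictly $\alpha$-stable $S$. It is of *type* $0$ if $\mathbb P(|X|>x)$ is slowly varying and the law of $X/|X|$ given $|X|>x$ converges as $x\to\infty$. A type is *admissible* if $\alpha<\min\{p,2\}$ or $\alpha=p=2$.

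The direct statement is classical [1], [2], [15, Ch. 7].

**Fact 1.** If $X$ is of admissible type $\alpha>0$, then $(S_n,V_n)/a_n\Rightarrow(S,V)$. For $\alpha<2$, $V$ is the $\ell_p$ norm of the jump lengths on $[0,1]$ of the Lévy process whose value at time one is $S$. For $\alpha=2$, $V^2=\mathbb E|S|^2$.

### B. The Converse

**Theorem 1.** *Let $0<p\le\infty$ and $d\ge1$. If $T_n\Rightarrow T$ and $T$ is not a.s. constant, then $X$ is of admissible type. Conversely, $T_n$ converges in distribution whenever $X$ is of admissible type.*

For type $0$, the limit lies on the unit sphere (Section VI). Fact 1 therefore gives the statement conjectured in [2], now for every $p$ and $d$.

**Corollary 1.** *A nonconstant limit of $T_n$ that is not concentrated on the unit sphere is also the limit for some strictly stable summands.*

We use two standard Tauberian results.

**Fact 2** ([16, Sec. XIII.5], [17, Cor. 8.1.7]).

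(a) For a finite measure $\pi$ on $[0,\infty)$, $t\int e^{-ty}\pi(dy)\to c$ as $t\to\infty$ iff $\pi([0,y])/y\to c$ as $y\to0$.

(b) Let $Q\ge0$, and let $\phi(b)=1-\mathbb Ee^{-bQ}$ be regularly varying at $0$ with index $\gamma\in[0,1]$. Then $\mathbb P(Q>x)/\phi(1/x)\to1/\Gamma(1-\gamma)$ as $x\to\infty$, the limit being $0$ if $\gamma=1$.

We write $D=s\,\partial/\partial s$. Asymptotic relations in $s$ refer to $s\to0$, and $c,C$ denote positive constants that do not depend on $s$.

## III. The Path Loss Process with Induced Fading

Through Section VI, assume that $T_n\Rightarrow T$ with $T$ nonconstant.

For $p<\infty$, put $Y=|X|$ and $k(y)=e^{-y^p}$. For $p=\infty$, $X$ is unbounded, since otherwise $|T_n|\to\infty$ in probability. In that case we put $k(y)=\mathbf 1\{y<1\}$ and $Y=|X|+U$, with $U$ independent and uniform on $(0,1)$, and we redefine $V_n=\max_{i\le n}Y_i$. This removes ties and does not change $T$.

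**Definition 3.** Let $N_t$ be Poisson with mean $t$, and let $H,H_1,H_2,\dots$ be iid with $\mathbb P(H>y)=k(y)$, all independent of each other and of the sample. Each summand $i\le N_t$ is a *user* with *path loss* $\xi_i=H_i/Y_i$. The *strongest user* has path loss $\zeta=\min_{i\le N_t}\xi_i$.

Thus $H^p$ is exponential for $p<\infty$, and $H=1$ for $p=\infty$. The distribution function of $\xi=H/Y$ is
$$\psi_0(s)=\mathbb E[1-k(sY)].$$
It is continuous and positive for $s>0$, and it tends to $0$ as $s\to0$. By concavity,
$$\psi_0(Ls)\le L^p\psi_0(s)\qquad(L\ge1,\ p<\infty).\tag{1}$$

**Lemma 1.** *Let $W_t=\zeta S_{N_t}$, with $W_t=0$ if $\zeta=\infty$. Then $W_t\Rightarrow W=HT$ as $t\to\infty$, with $H$ independent of $T$.*

*Proof:* Given the sample, $\zeta>s$ has probability $\prod_ik(sY_i)=k(sV_{N_t})$. Hence $W_t$ has the law of $HT_{N_t}$, and $T_{N_t}\Rightarrow T$. ∎

In the rest of this section and in Section IV, let $p\ge1$. Put $\Omega=\mathbb C^d$ for $p>1$ and $\Omega=\{u:|\mathrm{Re}\,u|<1\}$ for $p=1$. For $u\in\Omega$, define
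$$\psi_u(s)=1-\mathbb E\big[e^{s\,u\cdot X}k(sY)\big],\qquad \chi_u(s)=\mathbb E\big[e^{\xi\,u\cdot X};\,\xi\le s\big],\qquad \rho_u(s)=\frac{\psi_u(s)}{\psi_0(s)}.$$
The function $\psi_u(s)$ is analytic in $u$ and concave in real $u$. Taking expectations in
$$e^{\min(\xi,s)\,u\cdot X}=1+\int_0^s(u\cdot X)\,e^{r\,u\cdot X}\,\mathbf 1\{\xi>r\}\,dr$$
gives
$$\chi_u(s)=\psi_u(s)-\int_0^s u\cdot\nabla_u\psi_u(r)\,\frac{dr}{r}.\tag{2}$$
We have $|\xi X|\le H$, and conditioning on $H\le sY$ makes $H$ stochastically smaller. Hence, for real $u$,
$$\mathbb Ee^{-|u|H}\le\chi_u(s)/\psi_0(s)\le\mathbb Ee^{|u|H}.\tag{3}$$

**Lemma 2 (Strongest user).** *For real $u\in\Omega$ and $s_0>0$,*
$$\mathbb E\big[e^{u\cdot W_t};\,\zeta\le s_0\big]=\int_0^{s_0}t\,e^{-t\psi_u(s)}\,d\chi_u(s).\tag{4}$$

*Proof:* Almost surely at most one user is the strongest, so the left side is the expectation of a sum over users. Apply the Mecke formula. A user with path loss $s$ is the strongest with probability $e^{-t\psi_0(s)}$. The other users then form a Poisson process with path losses above $s$, and they contribute the factor $\exp\big(t\,\mathbb E[(e^{s\,u\cdot X}-1)k(sY)]\big)$. The product of the two factors is $e^{-t\psi_u(s)}$. ∎

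**Lemma 3.** *For all small $s$, the functions $u\mapsto\rho_u(s)$ are uniformly bounded on compact subsets of $\Omega$. By Cauchy's estimates, so are their derivatives in $u$.*

*Proof:* See App. A. ∎

## IV. The Dilation Law

For real $u\in\Omega$, put $\underline\rho(u)=\liminf_{s\to0}\rho_u(s)$ and $\mathcal U=\{u:\underline\rho(u)>0\}$. The function $\underline\rho$ is concave and continuous, with $\underline\rho(0)=1$. Thus $\mathcal U$ is an open convex neighborhood of $0$. For $p=1$ it is the open unit ball, because $\psi_u(s)\ge\psi_0((1-|u|)s)$.

**Lemma 4.** *Let $u\in\mathcal U$. Then $M(u)=\mathbb Ee^{u\cdot W}$ is finite, and there is $s_0$ such that $\psi_u\ge c\psi_0$ on $(0,s_0]$. The image $\pi_u$ of the measure $d\chi_u$ on $(0,s_0]$ under $\psi_u$ satisfies*
$$\pi_u([0,y])\sim M(u)\,y\qquad(y\to0).\tag{5}$$

*Proof:* Take $u'=(1+\varepsilon)u\in\mathcal U$, and $s_0$ such that $\psi_{u'}\ge c\psi_0$ on $(0,s_0]$. By concavity, a bound of the same form holds for $\psi_u$. By (3) and (4), $\mathbb E[e^{u'\cdot W_t};\zeta\le s_0]$ is bounded in $t$. Since $\mathbb P(\zeta>s_0)\to0$, uniform integrability and Lemma 1 show that (4) tends to $M(u)$. Now apply Fact 2(a). ∎

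To invert (5), we need $\psi_u$ to be monotone in an asymptotic sense.

**Definition 4.** The function $\psi_u$ is *almost increasing* if, for every $\varepsilon>0$, we have $\psi_u(s)\le(1+\varepsilon)\psi_u(s')$ whenever $s\le s'$ and $s'$ is small enough.

**Lemma 5.** *The function $\psi_u$ is almost increasing in the following cases:*

(a) *$1\le p<\infty$ and $u\in\mathcal U$;*

(b) *$p=\infty$, $\psi_0$ is regularly varying with positive index, and $u$ is real and small enough.*

The idea for (a) is that a turning point of $\psi_u$ would concentrate the mass of $\pi_u$, which (5) forbids. The proof is in App. B.

**Proposition 1 (Dilation law).** *In both cases of Lemma 5,*
$$\chi_u(s)\sim M(u)\,\psi_u(s),\tag{6}$$
$$\psi_u(s)\sim\psi_0(\lambda(u)s),\qquad\text{where}\quad\lambda(u)=\exp\Big(-\int_0^1\frac{M(vu)-1}{v}\,dv\Big).\tag{7}$$

*Proof:* See App. C. ∎

For a pure power law with $p=\infty$, (6) holds exactly and reduces to the case $k=1$ of [13, Lemma 6]. Here it follows from convergence alone. Together with (2), it is a transport equation in $(u,s)$, and (7) is its solution.

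## V. Regular Variation

**Proposition 2.** *For every $0<p\le\infty$, the function $\psi_0$ is regularly varying at $0$ with a finite index $\alpha\in[0,p]$.*

The proof has four cases. The bound $\alpha\le p$ follows from (1).

### A. The Case $1<p<\infty$

Suppose first that $\mathcal U=\mathbb R^d$. A positive concave function on $\mathbb R^d$ is constant, so $\underline\rho\equiv1$. Since $\rho_u+\rho_{-u}\le2$, we get $\rho_u(s)\to1$ for every real $u$. By (7), $\psi_0(\lambda(u)s)\sim\psi_0(s)$. If $\lambda\equiv1$, then $M\equiv1$ and $T=0$, which is excluded. Thus $\lambda(u)\ne1$ for some $u$, and the monotone function $\psi_0$ is slowly varying.

Otherwise, take $u_*\in\partial\mathcal U$, so that $\underline\rho(u_*)=0$. By (3) and (6),
$$\limsup_{s\to0}\rho_{vu_*}(s)\le C\underline\rho(vu_*)\qquad(0\le v<1).$$
Letting $v\to1$ and using Lemma 3 gives $\rho_{u_*}(s)\to0$.

Put $h(s)=-\partial_v\psi_{vu_*}(s)|_{v=1}$. Concavity and Lemma 3 give
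$$(1-o(1))\,\psi_0(s)\le h(s)\le C\psi_0(s).$$
Write $\Lambda(\delta)=\lambda((1-\delta)u_*)$. Taylor's formula at $u_*$, together with (7), yields
$$\limsup_{s\to0}\left|\frac{\psi_0(\Lambda(\delta)s)}{\delta\,h(s)}-1\right|\le C\delta,\tag{8}$$
with $C$ independent of $\delta\in(0,1)$. By (1) and (8), $\Lambda(\delta)^p\le C\delta$ for small $\delta$. Thus the continuous function $\Lambda$ tends to $0$ as $\delta\to0$.

Fix $\kappa\in(0,1)$. For each small $\delta$, choose $\delta'<\delta$ with $\Lambda(\delta')=\kappa\Lambda(\delta)$. Dividing the two instances of (8) eliminates $h$. It shows that all limit points of $\psi_0(\kappa s)/\psi_0(s)$ lie within a factor $1+O(\delta)$ of $\delta'/\delta$. Since $\delta$ is arbitrary, this ratio converges, and its limit is positive by (1). Hence $\psi_0$ is regularly varying.

### B. The Case $p=1$

This case and the next use an elementary lemma.

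**Lemma 6.** *If $r(s)$ is bounded and $C^1$, and $Dr=P(r)+o(1)$ for a nonzero polynomial $P$, then $r(s)$ converges as $s\to0$.*

*Proof:* Otherwise $r$ crosses some level $x$ with $P(x)\ne0$ in both directions at arbitrarily small $s$. But for small $s$, $Dr$ has the sign of $P(x)$ at every such crossing. ∎

For $p=1$ we have $|T|\le1$ and $\lambda(u)=\exp\mathbb E\log(1-u\cdot T)$. Put $\mu=\mathbb ET$ and $\sigma^2=\mathbb E|T-\mu|^2$. Since $T$ is nonconstant, $|\mu|<1$.

The functions
$$u\mapsto\frac{\psi_u(s)-\psi_0(\lambda(u)s)}{\psi_0(s)}$$
are analytic and uniformly bounded in a complex neighborhood of $0$. By (7), they tend to $0$ for real $u$. By Vitali's theorem, their Laplacians at $u=0$ also tend to $0$.

At $u=0$ we have $\Delta_u\psi_u=s^2\psi_0''$, $\nabla\lambda=-\mu$ and $\Delta\lambda=-\sigma^2$. Therefore
$$(1-|\mu|^2)\,s^2\psi_0''+\sigma^2s\,\psi_0'=o(\psi_0).$$
The local index $\iota=D\psi_0/\psi_0\in[0,1]$ then satisfies
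$$D\iota=\Big(1-\frac{\sigma^2}{1-|\mu|^2}\Big)\iota-\iota^2+o(1).$$
By Lemma 6, $\iota$ converges, so $\psi_0$ is regularly varying.

### C. The Case $p=\infty$

Here $\psi_0$ need not be smooth, and we work with two moments of $T$. Put
$$A(s)=\mathbb E[X\min(s,\xi)],\qquad B(s)=\tfrac12\,\mathbb E[|X|^2\min(s,\xi)^2].$$
These functions are $C^1$, because $\xi$ has a continuous law.

**Lemma 7.** *The moments $\mu=\mathbb ET$ and $\tau=\mathbb E|T|^2$ are finite, $B=O(\psi_0)$, and*
$$A=\mu\psi_0+o(\psi_0),\qquad B+\mu\cdot DA=\tfrac\tau2\psi_0+o(\psi_0),\qquad DB=2B-\psi_0+o(\psi_0).$$

*Proof:* See App. D. ∎

If $\mu=0$, then $B/\psi_0$ converges. If $\mu\ne0$, put $L=\mu\cdot A/|\mu|^2$, so that $L\sim\psi_0$. The bounded function $r=B/L$ satisfies
$$Dr=2r-1-\frac{r(\tau/2-r)}{|\mu|^2}+o(1),$$
and it converges by Lemma 6.

In both cases $B/\psi_0\to r_0$, where $r_0\ge1/2$ because $DB\ge0$. Hence $DB/B\to2-1/r_0$. It follows that $B$, and therefore $\psi_0$, is regularly varying with index $2-1/r_0\in[0,2)$.

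### D. The Case $p<1$

Now $|T_n|$ is close to $1$ only when one user dominates all the others. The law of $T$ thus controls the probability of decoding a user at a high threshold, which induced fading expresses in closed form. App. E shows that this forces regular variation.

## VI. Identification of the Limit

This section completes the proof of Theorem 1. Let $\alpha$ be the index in Prop. 2. By Fact 2(b), or directly when $p=\infty$,
$$\frac{\mathbb P(|X|>x)}{\psi_0(1/x)}\to\frac1{\Gamma(1-\alpha/p)}\qquad(x\to\infty).\tag{9}$$

### A. Index Zero

By (9), the tail of $|X|$ is slowly varying. For nonnegative iid variables with a slowly varying tail, the ratio of sum to maximum tends to $1$ in probability [1]. Applying this to $|X_i|$ and $|X_i|^p$ shows that $T_n$ differs by $o(1)$, in probability, from the direction of the longest summand.

Label the summands by their upper quantiles $y\in(0,1)$, breaking ties at random. For a continuous $f\ge0$ on the sphere, let $g(y)$ be the conditional mean of $f(X/|X|)$ given the label $y$, with $g=0$ where $X=0$. The mean of $f$ at the longest of $N_t$ summands is $\int_0^1te^{-ty}g(y)\,dy+o(1)$.

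By Fact 2(a), $y^{-1}\int_0^yg$ converges as $y\to0$. At $y=\mathbb P(|X|>x)$, this average equals $\mathbb E[f(X/|X|)\mid|X|>x]$. Hence $X$ is of type $0$.

Conversely, suppose that $X$ is of type $0$. The relative jumps of a slowly varying tail tend to zero, so $y^{-1}\int_0^yg$ converges along all $y\to0$. Integration by parts shows that $\int_0^1n(1-y)^{n-1}g(y)\,dy$ converges, and hence $T_n$ converges. With Fact 1, this proves the second assertion of Theorem 1.

### B. Positive Index

Choose $a_n$ with $n\psi_0(1/a_n)=1$. Then $a_n$ is regularly varying with index $1/\alpha$, and
$$\mathbb E\,k(rV_n/a_n)\to e^{-r^\alpha}\qquad(r>0).$$
Thus $V_n/a_n$ is tight, and so is $S_n/a_n=T_nV_n/a_n$.

**Lemma 8.** *The sequence $S_n/a_n$ converges in distribution.*

*Proof:* For $p<1$, see App. E. Let $p\ge1$. By (7), $\rho_u(s)\to\lambda(u)^\alpha$ for all small real $u$. By Lemma 3 and Vitali's theorem, $\rho_u(s)$ converges for every $u\in\Omega$. Hence, for $z\in\mathbb R^d$ and $r>0$,
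$$\mathbb E\big[e^{iz\cdot S_n/a_n}k(rV_n/a_n)\big]=\big(1-\psi_{iz/r}(r/a_n)\big)^n$$
converges. This expression differs from the characteristic function of $S_n/a_n$ by at most $1-e^{-r^\alpha}+o(1)$. Letting $r\to0$ and using tightness proves the lemma. ∎

Call the limit $S$. Since $a_{mn}/a_n\to m^{1/\alpha}$, a sum of $m$ independent copies of $S$ has the law of $m^{1/\alpha}S$. By the convergence criterion for triangular arrays, the Lévy measure of $S$ is the vague limit of $n\mathbb P(X/a_n\in\cdot)$ away from $0$.

If $\alpha<p$, (9) shows that this measure gives mass $cx^{-\alpha}$ to $\{|\cdot|>x\}$. Hence $S$ is nonconstant and $\alpha<2$.

If $\alpha=p$, the Lévy measure vanishes and $V_n/a_n\to1$ in probability. Then $S$ has the law of $T$, so it is a nonconstant Gaussian vector and $\alpha=2$.

In both cases $X$ is of admissible type. This proves Theorem 1. ∎

## VII. The Effect of the Norm

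The Euclidean structure was used only for $p=1$ and $p=\infty$. For the other exponents, the same proof applies when lengths are measured in any norm on $\mathbb R^d$. At $p=1$, this is no longer true.

**Proposition 3.** *Let $p=1$, and measure lengths in $\mathbb R^2$ by the $\ell_1$ norm. There is an $X$ for which $T_n$ has the same nonconstant law for every $n$, but $\psi_0$ is not regularly varying. In particular, $X$ is of no admissible type.*

*Proof:* Let $G,G',R$ be independent, with
$$\mathbb Ee^{-sG}=\mathbb Ee^{-sG'}=e^{-\sqrt s},\qquad \mathbb P(R=4^j)=2^{-j}\quad(j\ge1).$$
Put $X=R^2(G,G')$. Given the $R_i$, the sum $S_n$ has the law of $(\sum_iR_i)^2(G,G')$, and $V_n=\|S_n\|_1$. Hence $T_n$ has the law of $(G,G')/(G+G')$.

On the other hand, $\psi_0(s)=1-\mathbb Ee^{-2R\sqrt s}$ is of order $s^{1/4}$. If it were regularly varying, Fact 2(b) would make the tail of $R$ regularly varying. This is impossible, since that tail halves at each point $4^j$. ∎

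The example is analogous to the familiar Cauchy-mark exception in Breiman's problem.

## VIII. Conclusions

For every exponent and dimension, a self-normalized sum has a nonconstant limit only under strictly stable attraction or a slowly varying tail. Induced fading replaces the random norm by a single strongest user, and the resulting exact formula can be inverted without prior assumptions on the tail.

We have not classified the laws that give constant limits. Nor do we treat non-Gaussian limits under matrix normalization, or non-Euclidean lengths at $p=\infty$.

## Appendix A: Proof of Lemma 3

For $p=1$, the quantity $s(Y-u\cdot X)$ has nonnegative real part. Hence
$$|1-e^{-s(Y-u\cdot X)}|\le\min\{2,(1+|u|)sY\}\le C(1-e^{-sY}),$$
which proves the claim.

Let $p>1$, and put $t=1/\psi_0(s)$. The event $\{\zeta>s\}$ has probability $e^{-1}$, and on it $|sS_{N_t}|\le|W_t|$. By Lemma 1, the conditional laws of $sS_{N_t}$ given this event are tight as $s\to0$. They are compound Poisson, with Lévy measures $t\,\mathbb E[k(sY);sX\in\cdot\,]$.

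A tight family of infinitely divisible laws has bounded Lévy–Khintchine characteristics, because these converge along weakly convergent sequences [18, Thm. 8.7]. Therefore
$$\big|\mathbb E[sX\,k(sY);|sX|\le1]\big|+\mathbb E[|sX|^2k(sY);|sX|\le1]\le C\psi_0(s).\tag{10}$$

Now $\psi_0(s)-\psi_u(s)=\mathbb E[(e^{s\,u\cdot X}-1)k(sY)]$. For $|u|\le R$, the part with $|sX|\le1$ is $O(\psi_0)$ by (10) and Taylor's formula. On the remaining part, $sY>1$ and
$$(e^{RsY}+1)\,k(sY)\le C_R\,(1-k(sY)),$$
so that part is also $O(\psi_0)$. ∎

## Appendix B: Proof of Lemma 5

**Case (a).** For $p=1$, $\psi_u$ is increasing. Let $1<p<\infty$. We have
$$D\chi_u(s)=p\,\mathbb E\big[e^{s\,u\cdot X}(sY)^pk(sY)\big].$$
For every $R$ and all $y>0$, $y^p(1+y+y^p)e^{Ry}k(y)\le C_R(1-k(y))$. Thus $D\chi_u$ and $D^2\chi_u$ are $O(\psi_0)$, locally uniformly in complex $u$. By (2), $D\psi_u=D\chi_u+u\cdot\nabla_u\psi_u$. Lemma 3 and Cauchy's estimates then show that $D\psi_u$ and $D^2\psi_u$ are $O(\psi_0)$.

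We first prove that
$$s_n\to0\ \text{ and }\ D\psi_u(s_n)=0\quad\Longrightarrow\quad\rho_u(s_n)\to1.\tag{11}$$

Put $y_n=\psi_0(s_n)$ and $J=[s_ne^{-\delta},s_ne^{\delta}]$, with $0<\delta<1$. On $J$, the function $\psi_u$ varies by at most $C\delta^2y_n$. By (5), the $d\chi_u$-mass of $J$ is at most $(C\delta^2+o(1))y_n$. This mass is also at least $2\delta D\chi_u(s_n)-C\delta^2y_n$. Since $\delta$ is arbitrary, $D\chi_u(s_n)=o(y_n)$. In particular,
$$\mathbb E[(s_nY)^p;\,s_nY\le R]=o(y_n)\qquad\text{for every }R.$$

Fix $L>1$, and consider
$$\psi_{u/L}(Ls_n)-\psi_u(s_n)=\mathbb E\big[e^{s_nu\cdot X}\big(k(s_nY)-k(Ls_nY)\big)\big].$$
The part with $s_nY\le R$ is $o(y_n)$. The remaining part is at most $\varepsilon_Ry_n$, where $\varepsilon_R\to0$ as $R\to\infty$. So the difference is $o(y_n)$. The same argument with $u=0$ gives $\psi_0(Ls_n)\sim y_n$.

By Lemma 3, $|\rho_{u/L}(Ls_n)-1|\le C/L$ for large $n$. Hence $\limsup_n|\rho_u(s_n)-1|\le C/L$, and letting $L\to\infty$ proves (11).

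Now fix $\varepsilon\in(0,1)$. Choose $s_1\le s_0$ such that $|\rho_u-1|\le\varepsilon$ at every critical point of $\psi_u$ in $(0,s_1]$. Let $s<s'<s_1$, with $s'$ so small that $\psi_u(s')<\psi_u(s_1)$, and suppose that $\psi_u(s)>\psi_u(s')$.

The maximum of $\psi_u$ on $(0,s']$ is attained at an interior point $a$. Its minimum on $[a,s_1]$ is attained at an interior point $b$. Both are critical points, so
$$\psi_u(s)\le\psi_u(a)\le(1+\varepsilon)\psi_0(a)\le(1+\varepsilon)\psi_0(b)\le\frac{1+\varepsilon}{1-\varepsilon}\,\psi_u(b)\le\frac{1+\varepsilon}{1-\varepsilon}\,\psi_u(s').$$

**Case (b).** Let $\alpha>0$ be the index of $\psi_0$. Karamata's integral theorem gives $\int_0^s\psi_0(r)\,dr/r\sim\psi_0(s)/\alpha$. Since $H=1$, we have $d\chi_u\ge e^{-|u|}d\psi_0$. By (2) and Lemma 3, uniformly in $s\le s'$,
$$\psi_u(s')-\psi_u(s)\ge\big(e^{-|u|}-C|u|/\alpha\big)\big(\psi_0(s')-\psi_0(s)\big)-o(\psi_0(s')).$$
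For small $u$, the first term is nonnegative and $\psi_u\ge c\psi_0$. The claim follows. ∎

## Appendix C: Proof of Proposition 1

Fix $\varepsilon>0$. Since $\psi_u$ is almost increasing and $\psi_u\ge c\psi_0$ on $(0,s_0]$, for small $s$ we have
$$\pi_u\big([0,(1-\varepsilon)\psi_u(s)]\big)\le\chi_u(s)\le\pi_u\big([0,(1+\varepsilon)\psi_u(s)]\big).$$
Thus (5) gives (6). The same holds with $vu$ in place of $u$, for every $v\in[0,1]$.

In both cases of Lemma 5, there is $C$ such that
$$\limsup_{s\to0}\psi_0(Ls)/\psi_0(s)\le L^C\qquad(L\ge1).\tag{12}$$
Fix $\eta>0$, and put
$$F(v,s)=\int_s^{se^\eta}\psi_{vu}(r)\,\frac{dr}r,\qquad e(v,s)=\partial_vF+\frac{M(vu)-1}{v}\,DF.$$
Apply (2) and (6) at $s$ and at $se^\eta$, and subtract. This gives $e(v,s)=o(\psi_0(s))$ for each $v\in(0,1]$. Moreover, $|e(v,s)|\le C\psi_0(s)$ uniformly in $v$, by Lemma 3, (12) and the smoothness of $M$ on $\mathcal U$.

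Along the curve $s(v)=s\lambda(u)/\lambda(vu)$, the derivative of $F(v,s(v))$ is $e(v,s(v))$. Dominated convergence and (12) give
$$F(1,s)=F(0,\lambda(u)s)+o(\psi_0(s)).$$
Use this identity at $s$ and at $se^{-\eta}$. Since $\psi_u$ is almost increasing and $\psi_0$ is increasing,
$$\psi_0(\lambda(u)e^{-\eta}s)-o(\psi_0(s))\le\psi_u(s)\le\psi_0(\lambda(u)e^{\eta}s)+o(\psi_0(s)).$$
Letting $\eta\to0$ and using (12) proves (7). ∎

## Appendix D: Proof of Lemma 7

Put $m_1(s)=\mathbb E[sX;\xi>s]$ and $m_2(s)=\mathbb E[|sX|^2;\xi>s]$. Both are $O(\psi_0)$ by (10). Also,
$$DA=m_1,\qquad DB=m_2,\qquad A=m_1+\mathbb E[\xi X;\xi\le s],\qquad 2B=m_2+\mathbb E[|\xi X|^2;\xi\le s].$$
Since $|\xi X|\to1$ uniformly as $\xi\to0$, the last expectation is asymptotic to $\psi_0$. This proves the bound on $B$ and the third relation.

The label $\psi_0(\xi)$ of a user is uniform on $(0,1)$. Let $s(y)$ be any right inverse of $\psi_0$, and put $a(y)=m_1(s(y))$ and $b(y)=m_2(s(y))$. Let $\theta(y)$ and $\beta(y)$ be the conditional means of $\xi X$ and $|\xi X|^2$ given the label $y$. Then $|\theta|\le1$, and $\beta(y)\to1$ as $y\to0$.

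By the proof of Lemma 4, the variables $W_t\mathbf 1\{\zeta\le s_0\}$ have bounded exponential moments near the origin, for some $s_0$. Their first two moments therefore converge to those of $T$. Put $y_0=\psi_0(s_0)$. Conditioning on the strongest user as in Lemma 2 gives
$$\int_0^{y_0}te^{-ty}(\theta+ta)\,dy\to\mu,\qquad\int_0^{y_0}te^{-ty}\big(\beta+2t\,\theta\cdot a+tb+t^2|a|^2\big)\,dy\to\tau.\tag{13}$$

For $y<y'$, the vector $a(y)$ is within distance $y'-y$ of $\frac{s(y)}{s(y')}a(y')$. Hence, for each coordinate $j$, the positive and negative parts $a_j^\pm$ have the property that $a_j^\pm(y)+y$ is nondecreasing. Likewise, $b(y)+y$ is nondecreasing.

Take any sequence $s_n\to0$ with distinct values $\psi_0(s_n)=1/t_n$, and choose the inverse so that $s(1/t_n)=s_n$. By Helly's theorem, along a subsequence, $t_na(y/t_n)$ and $t_nb(y/t_n)$ converge pointwise to functions $a^*$ and $b^*$ of order $O(y)$. We may also assume that $\theta(y/t_n)$ converges weak-$*$ in $L^\infty$ to some $\theta^*$.

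Replace $t$ by $tt_n$ in (13) and pass to the limit. The first relation becomes
$$\int_0^\infty t^2e^{-ty}\Big(a^*(y)+\int_0^y\theta^*\Big)dy=\mu\qquad\text{for all }t>0.$$
By uniqueness of Laplace transforms,
$$a^*(y)+\int_0^y\theta^*=\mu y\tag{14}$$
for almost every $y$. The monotonicity above extends this to every $y>0$.

Thus $a^*$ is Lipschitz, and $2\theta^*\cdot a^*=2\mu\cdot a^*-(|a^*|^2)'$. After an integration by parts, the last term cancels the term $t^2|a^*|^2$ in the limit of the second relation in (13). What remains is
$$\int_0^\infty t^2e^{-ty}\big(y+2\mu\cdot a^*+b^*\big)\,dy=\tau\qquad\text{for all }t>0.$$
As before, it follows that for every $y>0$,
$$y+2\mu\cdot a^*(y)+b^*(y)=\tau y.\tag{15}$$

At $y=1$, (14) and (15) are the first two relations of the lemma along the subsequence. Since every sequence tending to $0$ has such a subsequence, the lemma follows. ∎

## Appendix E: Proofs of Proposition 2 and Lemma 8 for $p<1$

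*Proof of Proposition 2:* Put $Q=|X|^p$ and $\phi(b)=1-\mathbb Ee^{-bQ}=\psi_0(b^{1/p})$. In the sample of size $N_t$, let $w_i=Q_i/\sum_lQ_l$ and $w=\max_iw_i$. Define
$$f_j=\sum_{i:\,Q_i>0}\exp\Big(-j\,\frac{1-w_i}{w_i}\Big).$$
This is the mean number of users decoded at threshold $j$ when each intended link has exponential fading. The Mecke formula gives
$$F_t(j):=\mathbb Ef_j=t\,\mathbb E\big[e^{-t\phi(j/Q)};Q>0\big].\tag{16}$$
Let $\overline F(j)$ and $\underline F(j)$ be its upper and lower limits as $t\to\infty$.

Since $p<1$,
$$|T_{N_t}|\le w^{1/p-1},\qquad\big||T_{N_t}|-w^{1/p}\big|\le(1-w)^{1/p}.$$
Fix $\gamma>1$. There is $w_0\in(1/2,1)$ such that, for $w\ge w_0$, the quantity $p(1-|T_{N_t}|)$ is within a factor $\gamma$ of $(1-w)/w$. For $j\ge1$, each term of $f_j$ with $w_i\le w_0$ is at most $Cw_ie^{-cj}$. Therefore
$$f_{\gamma j}-Ce^{-cj}\le e^{-pj(1-|T_{N_t}|)}\le f_{j/\gamma}+e^{-cj}.$$
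The expectation of the middle term converges, so
$$\overline F(\gamma j)\le\underline F(j/\gamma)+Ce^{-cj}.$$

Concavity of $\phi$ in (16) gives $\overline F(\kappa j)\ge\overline F(j)/\kappa$ for $\kappa\ge1$. Also $\overline F(1)>0$, since otherwise $w\to0$ in probability and $T=0$. Thus $\overline F(j)\ge c/j$, and
$$\overline F(j/\gamma)\le\gamma^2\,\underline F(j/\gamma)+Ce^{-cj}.$$
Since $\gamma>1$ is arbitrary, $\underline F(j)/\overline F(j)\to1$ as $j\to\infty$.

Let $\pi_j$ be the law of $\phi(j/Q)$ on $\{Q>0\}$, divided by $\overline F(j)$. We claim that
$$\lim_{j\to\infty}\ \limsup_{y\to0}\ \big|\pi_j([0,y])/y-1\big|=0.$$
If not, choose $j_n\to\infty$ and levels $y_n$ at which the error is bounded away from zero. By (16), the $y_n$ can be taken so small that the Laplace transforms of $\pi_{j_n}(y_n\,\cdot)/y_n$ tend to $1/t$ for every $t>0$. The continuity theorem [16, Sec. XIII.1] then makes these measures converge to Lebesgue measure, which is a contradiction.

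Taking $y=\phi(j/q)$ in the claim shows that, as $q\to\infty$, all limit points of $\mathbb P(Q\ge q)/\phi(j/q)$ lie within a factor $1+\varepsilon_j$ of $\overline F(j)$, where $\varepsilon_j\to0$. Divide this statement by the same statement for $\kappa j$, and let $j\to\infty$. It follows that $\phi(\kappa b)/\phi(b)$ converges as $b\to0$, for every $\kappa\ge1$. Hence $\phi$ and $\psi_0$ are regularly varying. ∎

*Proof of Lemma 8:* If $\alpha=p$, then $V_n/a_n\to1$ and, by (9), $\max_i|X_i|/a_n\to0$ in probability. This gives $T=0$, which is excluded. Thus $\alpha<p$.

By (9), every subsequence of $n\mathbb P(X/a_n\in\cdot)$ has a vague limit point $\nu$ on $\mathbb R^d\setminus\{0\}$, with $\nu(|x|>r)=r^{-\alpha}/\Gamma(1-\alpha/p)$. Since $\alpha<p<1$, Karamata's integral theorem makes the small summands negligible in both the sum and the norm. It therefore suffices to show that $\nu$ is unique.

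For every $t>0$, the self-normalized sum of a Poisson process with intensity $t\nu$ has the law of $T$. Fix $u\in\mathbb R^d$, and put
$$g_j(s)=\int(s\,u\cdot x)^jk(s|x|)\,\nu(dx)=O(s^\alpha),\qquad j\ge1.$$
We have $\int(1-k(s|x|))\,\nu(dx)=s^\alpha$ and $\int_0^\infty s^{j-1}k(sV)\,ds=V^{-j}\Gamma(j/p)/p$. The moment formula for Poisson sums therefore gives
$$\frac{\Gamma(j/p)}{p}\,\mathbb E(u\cdot T)^j=\int_0^\infty e^{-ts^\alpha}\,\mathcal B_j\big(tg_1(s),\dots,tg_j(s)\big)\,\frac{ds}s.$$
Here $\mathcal B_j$ is the complete Bell polynomial. It equals its last argument plus a polynomial, without constant term, in the earlier ones.

By induction on $j$ and uniqueness of Laplace transforms, $g_j(s)=c_js^\alpha$, where $c_j$ is determined by $u$ and the law of $T$. Hence $T$ determines $\int(u\cdot x)^je^{-b|x|^p}\nu(dx)$ for all $b>0$.

A second Laplace inversion determines
$$\int(u\cdot x/|x|)^j\,f(|x|)\,\nu(dx)$$
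for every continuous $f$ with compact support in $(0,\infty)$. The case $j=0$ is already known. Since polynomials are dense in the continuous functions on the sphere, $\nu$ is unique. ∎
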